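\documentclass{article}

\usepackage{amsthm}
\usepackage{amsmath, amssymb}
\usepackage{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Kor}[Thm]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\KM}{\mathbf{K}^{M}}
\newcommand{\KMW}{\mathbf{K}^{MW}}
\newcommand{\I}{\mathbf{I}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\VSL}{\tilde{V}_{SL}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\coker}{coker}

\title{The cancellation of projective modules of rank $2$ in dimension $5$ and of corank $2$ in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $R$ be a smooth affine algebra over an algebraically closed field of arbitrary characteristic. If $\dim(R) \leq 5$, we prove that stably free $R$-modules of rank $2$ are free if and only if the Hermitian $K$-theory group $\VSL(R)$ vanishes and the fourth Chern class on $K_1Sp(R)$ is surjective. The second condition is automatic in dimension $\leq 4$ and cannot be omitted in dimension $5$. In every dimension $d \geq 4$, we also classify the modules which are stably isomorphic to an arbitrary projective module of rank $d-2$.
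\end{abstract}

\tableofcontents

\section{Introduction}

Let $R$ be a smooth affine algebra of dimension $d$ over an algebraically closed field $k$ and let $X = Spec(R)$. A finitely generated projective $R$-module $P$ is called cancellative if every module which is stably isomorphic to $P$ is isomorphic to $P$. One would like to decide when this happens and, if it does not, to list the modules in the stable class of $P$.

Projective modules of rank $\geq d$ are cancellative by a theorem of Suslin \cite{S1}. In rank $d-1$, the same was shown for free modules in \cite{FRS} if $(d-1)! \in k^{\times}$, and for all projective modules in \cite{F} if $d! \in k^{\times}$. In rank $d-2$, cancellation fails by the examples of Mohan Kumar \cite{MK}. The first case is that of rank $2$ in dimension $4$. Here Syed \cite[Theorem 3.19]{Sy1} proved, for $6 \in k^{\times}$, that the freeness of all stably free modules of rank $2$ is equivalent to the vanishing of the group
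\[
\VSL(R) \cong \ker\big(K_0Sp(R) \rightarrow K_0(R)\big).
\]
Under the same hypotheses, this group was later shown to classify the oriented modules in the stable class of $R^2$ (cp. \cite{Sy2}) and of any oriented module of rank $2$ (cp. \cite[Theorem 4.13]{BOS}).

In this paper we extend these results to dimension $5$ and to all characteristics. We write $H^{i,j}(X) = H^i(X,\Z(j))$ for motivic cohomology. There are Chern classes
\[
c_j : K_1(R) \rightarrow H^{2j-1,j}(X) = CH^j(X,1),
\]
which we also apply to $K_1Sp(R)$ by means of the forgetful map. Our first main result is the following (cp. Theorem \ref{Main} and Proposition \ref{Ex5}):\\\\
\textbf{Theorem A.} Let $R$ be a smooth affine algebra of dimension $\leq 5$ over an algebraically closed field. All stably free $R$-modules of rank $2$ are free if and only if
\begin{itemize}
\item[(i)] $\VSL(R) = 0$ and
\item[(ii)] $c_4 : K_1Sp(R) \rightarrow H^{7,4}(X)$ is surjective.
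\end{itemize}
Condition (ii) always holds in dimension $\leq 4$. Over every algebraically closed field there is a smooth affine algebra of dimension $5$ which satisfies (i) but not (ii).\\\\
So $4$ is the largest dimension in which $\VSL(R)$ alone decides the question. In fact, we classify the oriented modules in the stable class of any oriented module of rank $2$ in dimension $\leq 5$ (cp. Theorem \ref{Oriented}).

Our second main result treats rank $d-2$ in every dimension. It makes no assumption on the determinant or the Chern classes of the module (cp. Theorem \ref{Classification}):\\\\
\textbf{Theorem B.} Let $R$ be a smooth affine algebra of dimension $d \geq 4$ over an algebraically closed field and let $P$ be a projective $R$-module of rank $d-2$. The isomorphism classes of modules stably isomorphic to $P$ are in bijection with the cokernel of
\[
K_1(R) \rightarrow H^{2d-3,d-1}(X), \qquad \beta \mapsto \sum_{i=1}^{d-1} c_i(\beta)\, c_{d-1-i}(P).
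\]
This cokernel is killed by $(d-2)!$. In particular, $P$ is cancellative if and only if the displayed homomorphism is surjective.\\\\
The answer really depends on $P$. In characteristic $0$ and for every $d \geq 4$, we construct an algebra over which $R^{d-2}$ is cancellative, while the cokernel for a suitable sum of invertible modules is $\Z/(d-2)!$ (cp. Proposition \ref{ExP}). We do not treat singular algebras, and we obtain no criterion for rank $2$ in dimension $\geq 6$.

Both theorems come from one statement (cp. Theorem \ref{Lifting}): on a smooth affine variety of dimension $\leq m+1$, the homotopy classes of nowhere vanishing sections of a bundle of rank $m \geq 3$ can be computed as if $\A^m \setminus 0$ were the Eilenberg--MacLane space $K(\Z(m),2m-1)$. Several ideas in the proof are borrowed. The enumeration of bundles by twisted Chern classes is due to James and Thomas \cite{JT}; Du \cite{D} carried it over to motivic homotopy theory for ranks $d$ and $d-1$. Fasel \cite{F} killed obstruction groups by showing that they are both torsion and divisible. The comparison of spheres with Eilenberg--MacLane spaces by weight goes back to Voevodsky \cite{V1} and is central to the proof of Murthy's splitting conjecture in characteristic $0$ by Asok, Bachmann and Hopkins \cite{ABH}. What allows us to go one rank lower is a vanishing theorem in degree $d-1$ which includes torsion at the characteristic (cp. Proposition \ref{Vanishing}).

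Sections \ref{2.1}--\ref{2.3} contain the motivic homotopy theory that we need, and Section \ref{2.4} contains the vanishing theorem. We prove the statement on sections in Section \ref{3.1} and study twisted Chern classes in Section \ref{3.2}. The classification results follow in Section \ref{3.3} and the examples in Section \ref{3.4}.

\section{Preliminaries}

Throughout, $k$ is an algebraically closed field and all projective modules are finitely generated. We may and do assume that $X = Spec(R)$ is connected.

\subsection{Motivic homotopy theory}\label{2.1}

A \emph{space} (resp. \emph{spectrum}) is an $\A^1$-invariant Nisnevich sheaf of $\infty$-groupoids (resp. spectra) on smooth $k$-schemes. Thus spectra are $S^1$-spectra. Presheaves are regarded as spaces by motivic localization, and all functors are extended to essentially smooth schemes by filtered colimits. We write $\pi_i$ for homotopy sheaves and put $T^m = \A^m/(\A^m \setminus 0) \simeq S^m \wedge \Gm^{\wedge m}$. A spectrum is $c$-connective if $\pi_i = 0$ for $i<c$. Strictly $\A^1$-invariant sheaves and the complexes $\Z(q)$ are regarded as spectra.

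We use the following results of Morel \cite{Mo}.
\begin{itemize}
\item Homotopy sheaves of spectra are strictly $\A^1$-invariant, and such sheaves are unramified. One has $\pi_i(\Omega^q_{\Gm}E) = \pi_i(E)_{-q}$, the $q$-fold contraction.
\item Suspension spectra are connective, and connectivity is additive under smash products. The first non-trivial homotopy sheaf of a simply connected space is that of its suspension spectrum.
\item For $q \geq 1$ and $\bA$ strictly $\A^1$-invariant, $Hom(\KMW_q,\bA) = \bA_{-q}(k)$. For $m \geq 3$, the space $\A^m \setminus 0$ is $(m-2)$-connected with $\pi_{m-1} = \KMW_m$.
\end{itemize}

If $X$ is smooth affine and $G = GL_n$ or $Sp_n$, then $\pi_0\Map(X,BG)$ is the set of isomorphism classes of projective, resp. symplectic, $R$-modules of rank $n$. Moreover, $\Omega BG \simeq G$ and $G(R) \rightarrow \pi_0\Map(X,G)$ is surjective (cp. \cite{AHW}).

Let $B \rightarrow Y$ be a map of connected spaces with simply connected fiber $F$ and $\pi_1(Y) = \Gm$. A map $X \rightarrow Y$ determines a line bundle $\mathcal{L}$ and twisted sheaves $\pi_j(F)(\mathcal{L})$ on $X$. The Moore--Postnikov tower (cp. \cite[Section 6.1]{AF}) shows that its space of lifts to $B$ is non-empty and connected if
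\begin{equation}\label{obstruction}
H^i(X,\pi_j(F)(\mathcal{L})) = 0 \quad \text{for all } i \geq j.
\end{equation}

In every characteristic, the kernel of $\KMW_q \rightarrow \KM_q$ is $\I^{q+1}$, and $\I^q/\I^{q+1} = \KM_q/2$ (cp. \cite{Mo}, \cite{OVV} and, in characteristic $2$, \cite{Ka}, \cite{C}). For a prime $\ell \neq char(k)$, the complex $\Z/\ell(q)$ is the truncation in degrees $\leq q$ of the derived direct image of $\mu_\ell^{\otimes q}$ from the \'etale site \cite{V2}. For $p = char(k)$, one has $\Z/p(q)[q] = \KM_q/p = \Omega^q_{\log}$ \cite{GL}. Hence there is a cofiber sequence
\begin{equation}\label{tau}
D_q \rightarrow \Z/2(q)[q] \rightarrow \KM_q/2,
\end{equation}
where $D_q = \Z/2(q-1)[q]$ if $char(k) \neq 2$ and $D_q = 0$ otherwise. If a field $F$ has transcendence degree $<q$ over $k$, then $I^q(F) = 0$ and $K^{MW}_q(F) = K^M_q(F)$ is divisible.

\subsection{Effective spectra and spaces}\label{2.2}

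A spectrum is \emph{$q$-effective} if it lies in the localizing subcategory generated by the spectra $\Sigma^\infty T^q \wedge U_+$ with $U$ smooth. A pointed space is $q$-effective if its suspension spectrum is. Every spectrum $E$ sits in a cofiber sequence
\[
f_qE \rightarrow E \rightarrow L_qE
\]
in which $f_qE$ is $q$-effective and $L_qE$ is \emph{$L_q$-local}, i.e. $\Omega_T^qL_qE = 0$. We put $s_q = f_q/f_{q+1}$. By purity, the value of an $L_q$-local spectrum on a smooth scheme does not change if a closed subset of codimension $\geq q$ is removed.

For a finitely generated field $F$ over $k$, let $\hat\Delta^n_F$ be the semi-localization of the algebraic $n$-simplex over $F$ at its vertices. Strictly $\A^1$-invariant sheaves have no higher cohomology on it (cp. \cite{CHK}).

\begin{Thm}[Levine {\cite[Theorems 6.4.2, 7.1.1, 7.4.2, 9.0.3, 10.5.1]{L}}]\label{Levine}
Let $q \geq 0$.
\begin{itemize}
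\item[a)] One has $\Omega_Tf_{q+1} \simeq f_q\Omega_T$.
\item[b)] The spectrum $(s_0E)(F)$ is the realization of $E(\hat\Delta^\bullet_F)$.
\item[c)] The functor $\omega^\infty$ from $T$-spectra to spectra commutes with $f_q$, and the zero slice of the sphere $T$-spectrum is the motivic cohomology spectrum.
\item[d)] The algebraic $K$-theory spectrum $\mathcal{K}$ satisfies $s_q\mathcal{K} \simeq \Z(q)[2q]$.
\end{itemize}
\end{Thm}

In particular, $\Z(q)$ is $q$-effective. It is also $L_{q+1}$-local, as $\Omega_T^q\Z(q)[2q] = \Z$. The next three lemmas are formal; for related statements, see \cite{ABH} and \cite{Ma}.

\begin{Lem}\label{Connectivity}
If $\Omega^q_{\Gm}E$ is $c$-connective, then so is $f_qE$. In particular, $f_q$ and $L_q$ preserve $c$-connective spectra.
\end{Lem}

\begin{proof}
Put $E_0 = E$ and let $E_{i+1}$ be the cofiber of the counit $\Gm^{\wedge q} \wedge \Omega^q_{\Gm}E_i \rightarrow E_i$. The functor $\Omega^q_{\Gm}$ turns the counit into a split epimorphism and hence $E_i \rightarrow E_{i+1}$ into the zero map. So $L_qE$ is the colimit of the $E_i$. Thus $f_qE$ is a colimit of iterated extensions of the spectra $\Gm^{\wedge q} \wedge \Omega^q_{\Gm}E_i$, which are $c$-connective by induction.
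\end{proof}

Consequently, if $L_qE$ is $c$-connective and $E'$ is $c'$-connective, then $L_q(E \wedge E') = L_q(L_qE \wedge E')$ is $(c+c')$-connective.

\begin{Lem}\label{Fibers}
Let $F \rightarrow B \rightarrow Y$ be a fiber sequence of pointed spaces with $Y$ connected.
\begin{itemize}
\item[a)] If $F$ is $q$-effective and $\Omega Y$ is $1$-effective, then $\Sigma F \rightarrow Y/B$ has a $(q+1)$-effective cofiber.
\item[b)] If $Y$ is simply connected and $Y/B$ is $q$-effective, then $F$ is $q$-effective.
\end{itemize}
\end{Lem}

\begin{proof}
Let $G = \Omega Y$. The map $B \rightarrow Y$ is the realization of the map of bar constructions $G^\bullet \times F \rightarrow G^\bullet$. The skeleta give an exhaustive filtration of $\Sigma^\infty(Y/B)$ with layers $\Sigma^\infty(\Sigma G)^{\wedge r} \wedge \Sigma F$, $r \geq 0$. This proves a).

In b), suppose that $L_q\Sigma^\infty\Sigma F$ is $c$-connective; this holds for $c=0$. As $G$ is connected, $L_q$ of each layer with $r \geq 1$ is $(c+2)$-connective. Since $L_q\Sigma^\infty(Y/B) = 0$, it follows that $L_q\Sigma^\infty\Sigma F$ is $(c+1)$-connective. By induction it is zero.
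\end{proof}

\begin{Lem}\label{Loops}
Let $E$ be a $1$-connective and $q$-effective spectrum. Then $\Omega^\infty E$ is $q$-effective, and $\Sigma^\infty\Omega^\infty E \rightarrow E$ has a $2q$-effective cofiber.
\end{Lem}

\begin{proof}
The spectrum $E$ is the colimit of the $1$-connective spectra $E_j = \Sigma^{-j}\Sigma^\infty\Omega^\infty\Sigma^jE$. Since $\Omega^\infty\Sigma^{j+1}E$ is the bar construction of $\Omega^\infty\Sigma^jE$, the cofiber $E_{j+1}/E_j$ has an exhaustive filtration with layers $\Sigma^{(j+1)(r-1)}E_j^{\wedge r}$, $r \geq 2$.

Suppose that $L_qE_0$ is $c$-connective. By induction on $j$, each $L_qE_j$ is $c$-connective and each $L_q(E_{j+1}/E_j)$ is $(c+2)$-connective. As $L_qE = 0$, the spectrum $L_qE_0$ is then $(c+1)$-connective. So $L_qE_0 = 0$. It follows that all $E_j$ are $q$-effective and all the layers are $2q$-effective.
\end{proof}

We say that a sheaf has \emph{weight $\geq q$} if it is $\pi_0$ of a connective $q$-effective spectrum. For example, this holds for the first non-trivial homotopy sheaf of a simply connected $q$-effective space.

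\begin{Lem}\label{Ideal}
Let $d \geq 1$.
\begin{itemize}
\item[a)] The spectrum $\I^{d+1}$ is $d$-effective.
\item[b)] Let $0 \rightarrow \mathbf{Q} \rightarrow \mathbf{M} \rightarrow \I^j \rightarrow 0$ be an exact sequence of strictly $\A^1$-invariant sheaves with $j \in \{d,d+1\}$. If $\mathbf{M}$ has weight $\geq d$ and $\mathbf{Q}_{-d} = 0$, then $\mathbf{Q} = 0$.
\end{itemize}
\end{Lem}

\begin{proof}
By (\ref{tau}), $\KM_j/2$ is $(j-1)$-effective. So for $r<d$ the spectrum $\Omega^r_{\Gm}s_r\I^j = s_0\I^{j-r}$ is independent of $j \geq d+1$. By Theorem \ref{Levine} b), its $i$-th homotopy group at a field $F$ is a subquotient of $\I^{j-r}(\hat\Delta^i_F)$, which vanishes for large $j$. Hence $s_r\I^{d+1} = 0$ for all $r<d$, which proves a).

By a) and (\ref{tau}), $L_d\I^d = \Sigma D_d$ is $2$-connective. In b), $\mathbf{Q}$ is $L_d$-local, so $[\I^j,\Sigma\mathbf{Q}] = 0$ and the sequence splits. But $Hom(\mathbf{M},\mathbf{Q}) = 0$, since $\mathbf{M}$ has weight $\geq d$.
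\end{proof}

\subsection{The first slice of a sphere}\label{2.3}

In characteristic $0$, the next statement comes from the geometry of symmetric powers (cp. \cite{V1}, \cite{ABH}); for recent work on Eilenberg--MacLane spaces in positive characteristic, see \cite{BH}. We include a direct proof which works in all characteristics.

\begin{Prop}\label{Slice}
For $m \geq 1$, the fundamental class induces an equivalence $L_{m+1}\Sigma^\infty T^m \simeq \Z(m)[2m]$.
\end{Prop}

\begin{proof}
Put $L = L_{m+1}$, $E = L\Sigma^\infty T^m$ and $Q = \omega^\infty\Sigma_T^\infty T^m$. For $U$ smooth affine, let $\Phi_N(U)$ be the set of framed correspondences of level $N$ from $U$ to $T^m$. An element $x$ consists of a closed subset $Z \subset \A^N_U$ finite over $U$, an affine \'etale neighborhood $W$ of $Z$, and a morphism $\varphi: W \rightarrow \A^{N+m}$ vanishing exactly on $Z$, up to refinement of $W$. We give $Z$ the scheme structure $\varphi^{-1}(0)$. One has $\Phi_0 = T^m$, and the map $\Phi_N \rightarrow \Phi_{N+1}$ inserts the new coordinate $t_{N+1}$ after $\varphi_N$. By a theorem of Garkusha and Panin \cite[Theorem 4.1]{GP} (with \cite{DP} in characteristic $2$), the colimit of the $\Phi_N$ is motivically equivalent to $\Omega^\infty Q$, compatibly with the maps from $T^m$.

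We claim that $\Sigma^\infty T^m \rightarrow E$ extends over $\Sigma^\infty\Phi_N$ for every $N \geq 1$.

Call $x$ \emph{simple} if $Z \rightarrow U$ is a closed immersion and $J(\varphi) = \det(\partial\varphi_i/\partial t_j)_{i,j \leq N}$ is invertible on $Z$. Simple elements form a subpresheaf $\Phi'_N$ containing $\Phi_0$. If $x$ is simple, then near $Z$ the scheme $\{\varphi_1 = \dots = \varphi_N = 0\}$ is an \'etale neighborhood of $Z$ in $U$. Restricting $(\varphi_{N+1},\dots,\varphi_{N+m})$ to it defines a retraction $\Phi'_N \rightarrow \Phi_0$. So the canonical map extends to a map $e: \Phi'_N \rightarrow \Omega^\infty E$.

Now let $x \in \Phi_N(U)$ be arbitrary. Let $V$ be the vector space of affine-linear maps $v: \A^N \rightarrow \A^{N+m}$, and let $U^h$ be the henselization of $U \times V$ along $U \times 0$. The zero scheme of $\varphi+v$ in $W \times_U U^h$ restricts to the finite scheme $Z$ over $U$. By Zariski's main theorem and the lifting of idempotents, it has a unique open and closed subscheme which is finite over $U^h$ and restricts to $Z$. This subscheme embeds into $\A^N_{U^h}$ by Nakayama's lemma. Together with $\varphi+v$, it defines an element $\tilde{x} \in \Phi_N(U^h)$ which restricts to $x$. Let $U' \subset U^h$ be the largest open subset on which $\tilde{x}$ is simple. The scheme $U^h$, the element $\tilde{x}$ and the subset $U'$ are functorial in $(U,x)$.

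A geometric point of $U^h$ lies outside $U'$ only if $\varphi+v$ has two zeros with distinct images in $\A^N$, or a zero at which $J(\varphi+v)$ vanishes. The values of $v$ at two distinct points can be prescribed independently, so the first case occurs in codimension at least $2(N+m)-2N = 2m$. The value and the differential of $v$ at one point can also be prescribed independently, so the second case occurs in codimension at least $(N+m+1)-N = m+1$. Hence $E(U^h) \simeq E(U')$. Taking limits over the category of pairs $(U,x)$, we obtain a map
\[
E(\Phi'_N) \xrightarrow{\ \tilde{x}^*\ } \lim E(U') \simeq \lim E(U^h) \longrightarrow \lim E(U) = E(\Phi_N).
\]
If $x$ is simple, then $U'$ contains $U$ and therefore equals $U^h$. So this map is a section of the restriction $E(\Phi_N) \rightarrow E(\Phi'_N)$. Applying it to $e$ proves the claim.

By the claim, each map $E \rightarrow L\Sigma^\infty\Phi_N$ is split injective. By Lemma \ref{Loops} and Theorem \ref{Levine} c), the colimit of the targets is $L\Sigma^\infty\Omega^\infty Q \simeq LQ \simeq \Z(m)[2m]$. As $T^m$ is compact, $\Omega_T^mE \rightarrow \Omega_T^m\Z(m)[2m] = \Z$ is injective on homotopy sheaves. Its image contains $1$, so it is an equivalence. The cofiber of $E \rightarrow \Z(m)[2m]$ is thus both $m$-effective and $L_m$-local, and hence zero.
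\end{proof}

\begin{Kor}\label{Fm}
Let $m \geq 3$ and let $F_m$ be the fiber of the fundamental class $\A^m \setminus 0 \rightarrow K(\Z(m),2m-1)$. Then $F_m$ is $(m-2)$-connected and $(m+1)$-effective, its homotopy sheaves are torsion, and $\pi_{m-1}(F_m) = \I^{m+1}$.
\end{Kor}

\begin{proof}
Both spaces are $(m-2)$-connected, and on $\pi_{m-1}$ the map is the epimorphism $\KMW_m \rightarrow \KM_m$. Its cofiber is $(m+1)$-effective by Proposition \ref{Slice} and Lemma \ref{Loops}. So $F_m$ is $(m+1)$-effective by Lemma \ref{Fibers} b). Over a field which is not formally real, the fundamental class is a rational equivalence by \cite[Theorem 5]{AFH}; so the homotopy sheaves of $F_m$ are torsion. Finally, $\pi_{m-1}(F_m)$ is an extension of $\I^{m+1}$ by a quotient of $\pi_mK(\Z(m),2m-1)$. This quotient vanishes by Lemma \ref{Ideal} b).
\end{proof}

\subsection{A vanishing theorem}\label{2.4}

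\begin{Lem}\label{Artin}
Let $X$ be smooth affine, $n \geq 1$ and $i > q \geq \dim(X)$. Then $H^i(X,\Z/n(q)) = 0$. In particular, if $q \geq \max(2,\dim(X))$, then $H^{2q-1,q}(X)$ is divisible and $CH^q(X)$ is torsion-free.
\end{Lem}

\begin{proof}
We may assume that $n$ is prime. Suppose that $n \neq char(k)$. Artin's vanishing theorem for the affine open subsets of $X$ shows that $\Z/n(q)$ computes \'etale cohomology on $X$. The same theorem for $X$ then gives the statement.

Now let $n = p = char(k)$. We have to show that $\Omega^q_{\log}$ has no higher Zariski cohomology, and may assume that $q = \dim(X)$. Then $\Omega^q_{\log}$ is the kernel of $1-C$ on $\Omega^q$, where $C$ is the Cartier operator. It suffices to show that $1-C$ is surjective on $\Omega^q(U)$ for every affine open $U$.

Choose algebra generators $x_1,\dots,x_r$ of $\mathcal{O}(U)$ and module generators $\omega_1,\dots,\omega_s$ of $\Omega^q(U)$. Let $M_t$ be the $k$-span of the forms $x^a\omega_j$ with all exponents $\leq t$. Since $C(g^p\omega) = gC(\omega)$, there is a constant $c$ with $C(M_t) \subset M_{t/p+c}$. So $\Omega^q(U)$ is a union of finite-dimensional $C$-stable subspaces. On each of them $1-C$ is surjective, because $C$ is $p^{-1}$-linear and $k$ is algebraically closed.
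\end{proof}

\begin{Lem}\label{Curves}
Let $d \geq 4$, let $\bA$ be a torsion sheaf of weight $\geq d$ and put $\Lambda = \bA_{-d}(k)$. If $F$ is the function field of a curve over $k$, then the product $K_1^{MW}(F) \otimes \Lambda \rightarrow \bA_{-(d-1)}(F)$ is surjective.
\end{Lem}

\begin{proof}
Put $\bB = \bA_{-(d-1)}$. We use Morel's residues and transfers on contracted sheaves, their compatibility with products by Milnor--Witt symbols, and the reciprocity law on projective curves (cp. \cite[Section 4.2, Lemma 5.10, Corollary 5.30]{Mo}). On finite extensions of $F$ we have $I^2 = 0$. So there $K_1^{MW}$ is the multiplicative group and its transfers are norms.

\emph{Step 1: $\bB(F)$ is generated by elements $tr_{F'/F}([f]b)$, where $F'/F$ is finite, $f \in F'^{\times}$ and $b \in \bB_{-1}(F')$.} By Theorem \ref{Levine} a), $\bB$ has weight $\geq 1$. By Theorem \ref{Levine} b), every element of $\bB(F)$ is therefore of the form $\beta(0)-\beta(1)$, where $\beta \in \bB(F(t))$ is unramified at $0$ and $1$. Apply reciprocity on $\PP^1_F$ to $[g]\beta \in \bA_{-(d-2)}(F(t))$ with $g = t/(t-1)$. As $-1$ is a square, the residues at $0$ and $1$ are $\beta(0)$ and $-\beta(1)$. The residue at any other point $x$ is $-[g(x)]\partial_x\beta$. This proves Step 1.

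\emph{Step 2: For $b \in \bB_{-1}(F')$ there is $\lambda \in \Lambda$ such that $b = \lambda$ over a finite extension $F''$ of $F'$.} This is Suslin's rigidity argument \cite{S2}. Choose a smooth affine curve $C$ with function field $F'$ such that $b \in \bB_{-1}(C)$, and choose $n \geq 1$ with $nb = 0$. Let $K$ be an algebraic closure of $F'$, let $x_1 \in C(K)$ be the generic point and let $x_0 \in C(k)$.

The generalized Jacobian of the smooth compactification of $C_K$, with the reduced boundary as modulus, is semi-abelian. So its group of $K$-points is divisible by all integers, including the characteristic. Hence $x_1-x_0 = nD + div(g)$, where $D$ is a divisor on $C_K$ and $g$ takes the value $1$ on the boundary. The residues of $[g]b$ on the boundary vanish. Since $GW(K) = \Z$, its residue at $x \in C(K)$ is $ord_x(g)\,b(x)$. Reciprocity gives $b(x_1)-b(x_0) = n\,b(D) = 0$. So we can take $\lambda = b(x_0)$.

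\emph{Step 3.} By Tsen's theorem, $f$ is the norm of some $f'' \in F''^{\times}$. The projection formula gives
\[
[f]b = tr_{F''/F'}([f'']b) = tr_{F''/F'}([f'']\lambda) = [f]\lambda.
\]
Thus $tr_{F'/F}([f]b) = [N_{F'/F}(f)]\lambda$, and the lemma follows from Step 1.
\end{proof}

\begin{Prop}\label{Vanishing}
Let $X$ be smooth affine of dimension $d \geq 4$, let $\mathcal{L}$ be a line bundle on $X$, and let $\bA$ be a strictly $\A^1$-invariant torsion sheaf with an action of $\Gm$. Then $H^d(X,\bA(\mathcal{L})) = 0$. If $\bA$ has weight $\geq d$, then also $H^{d-1}(X,\bA(\mathcal{L})) = 0$.
\end{Prop}

\begin{proof}
Let $\Lambda = \bA_{-d}(k) = Hom(\KMW_d,\bA)$ and consider the evaluation map $\KMW_d \otimes \Lambda \rightarrow \bA$. For $\lambda \in \Lambda$, the assignment
\[
(u,a_1,\dots,a_d) \mapsto u \cdot \lambda([a_1]\cdots[a_d]) - \lambda([a_1]\cdots[a_d])
\]
defines an element of $\bA_{-d-1}(k)$, i.e. a homomorphism $\KMW_{d+1} \rightarrow \bA$ of finite order. It vanishes on fields of transcendence degree $\leq d$, where $K^{MW}_{d+1}$ is divisible. So over $X$ the group $\Gm$ acts trivially on the image of the evaluation map. Since $\KMW_d = \KM_d$ over $X$, we obtain a morphism
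\[
ev: \KM_d \otimes \Lambda \rightarrow \bA(\mathcal{L})
\]
of Nisnevich sheaves on $X$ which is the evaluation map in every local trivialization of $\mathcal{L}$.

The cohomology of both sheaves is computed by their Gersten complexes. For $\bA(\mathcal{L})$, the term in degree $i$ is isomorphic to $\bigoplus_{x \in X^{(i)}}\bA_{-i}(k(x))$. In degree $d$ the map $ev$ is bijective, so it is surjective on $H^d$. If $\bA$ has weight $\geq d$, then $ev$ is surjective in degree $d-1$ by Lemma \ref{Curves}, and hence it is surjective on $H^{d-1}$ as well.

It remains to see that $H^i(X,\KM_d \otimes \Lambda) = 0$ for $i = d-1,d$. As $\Lambda$ is torsion, we may replace it by $\Z/n$. For dimension reasons, $H^i(X,\KM_d/n)$ is then a quotient of $H^{d+i}(X,\Z/n(d))$, which vanishes by Lemma \ref{Artin}.
\end{proof}

\section{Twisted Chern classes and cancellation}

In this section we prove the lifting theorem and apply it to the general linear and the symplectic groups. We then show by examples that none of the terms in the resulting criteria can be dispensed with.

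\subsection{A lifting theorem}\label{3.1}

For $m \geq 3$, let $Y_m$ be the fiber of $c_m: BGL_m \rightarrow K(\Z(m),2m)$. The cofiber of $BGL_{m-1} \rightarrow BGL_m$ is the Thom space of the universal bundle. So the Thom class defines a map $BGL_{m-1} \rightarrow Y_m$ over $BGL_m$. On the fibers over $BGL_m$, it induces the fundamental class of $\A^m \setminus 0$. Its own fiber is therefore $F_m$.

\begin{Thm}\label{Lifting}
Let $m \geq 3$ and let $X$ be smooth affine of dimension $\leq m+1$. For every map $X \rightarrow Y_m$, the space of lifts to $BGL_{m-1}$ is non-empty and connected.
\end{Thm}

\begin{proof}
Put $d = m+1$. After multiplying $X$ by an affine space, we may assume that $\dim(X) = d$.

By Corollary \ref{Fm}, the epimorphism $\I^d \rightarrow \KM_d/2$ defines a map $F_m \rightarrow K(\KM_d/2,d-2)$. The space $F_m$ is $d$-effective and the spectrum $D_d$ in (\ref{tau}) is $L_d$-local. So this map lifts to a map
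\[
\phi: F_m \rightarrow K(\Z/2(d),2d-2).
\]

The group $GL_m$ is $1$-effective, as it is a dense open subset of an affine space. Lemmas \ref{Loops} and \ref{Fibers} b), applied to $\Omega Y_m \rightarrow GL_m \rightarrow K(\Z(m),2m-1)$, show that $\Omega Y_m$ is $1$-effective. Since $\Z/2(d)$ is $L_{d+1}$-local, Lemma \ref{Fibers} a) shows that the adjoint $\Sigma F_m \rightarrow K(\Z/2(d),2d-1)$ of $\phi$ extends over $Y_m/BGL_{m-1}$. Let $Y'$ be the fiber of the resulting map $Y_m \rightarrow K(\Z/2(d),2d-1)$. We obtain a factorization
\[
BGL_{m-1} \rightarrow Y' \rightarrow Y_m,
\]
in which the fiber $F'$ of the first map is the fiber of $\phi$.

By Lemma \ref{Artin}, $H^i(X,\Z/2(d)) = 0$ for $i = 2d-2$ and $i = 2d-1$. So the spaces of lifts along $Y' \rightarrow Y_m$ are non-empty and connected. It remains to check (\ref{obstruction}) for $F'$.

The space $F'$ is $(d-3)$-connected and its homotopy sheaves are torsion. It is $d$-effective by Lemmas \ref{Loops} and \ref{Fibers} b). The sheaf $\pi_{d-2}(F')$ is an extension of $\I^{d+1}$ by a quotient of $\pi_{d-1}K(\Z/2(d),2d-2)$, and the latter sheaf is $\KM_{d-1}/2$ or zero. So $\pi_{d-2}(F') = \I^{d+1}$ by Lemma \ref{Ideal} b). This sheaf and all its twists vanish on $X$.

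Next, $K(\I^{d+1},d-2)$ is simply connected, and it is $d$-effective by Lemmas \ref{Ideal} a) and \ref{Loops}. By Lemma \ref{Fibers} b), the fiber of $F' \rightarrow K(\I^{d+1},d-2)$ is $d$-effective. This fiber is the $(d-2)$-connected cover of $F'$, so $\pi_{d-1}(F')$ has weight $\geq d$. Now Proposition \ref{Vanishing} gives (\ref{obstruction}) for $j = d-1$ and $j = d$. For $j>d$ it holds for dimension reasons.
\end{proof}

\subsection{Twisted Chern classes}\label{3.2}

Let $X = Spec(R)$ be smooth. The Chern class $c_j: K_1(R) \rightarrow H^{2j-1,j}(X)$ is the homomorphism induced on $\pi_1$ by $\Map(X,BGL) \rightarrow \Map(X,K(\Z(j),2j))$ at the trivial base point. For a projective module $P$, translation identifies $K_1(R)$ also with $\pi_1(\Map(X,BGL),P)$. By the Whitney formula on $S^1 \times X$, the homomorphism induced by $c_j$ at this base point is
\[
\Delta^j_P: K_1(R) \rightarrow H^{2j-1,j}(X), \qquad \beta \mapsto \sum_{i=1}^{j}c_i(\beta)\,c_{j-i}(P)
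\]
(cp. \cite{JT}, \cite{D}).

Let $u$ be a unit and $\mathcal{L}$ a line bundle. The automorphism $u$ of $\mathcal{L}$ represents $u \cdot [\mathcal{L}] \in K_1(R)$. It defines a line bundle on $S^1 \times X$ with first Chern class $c_1(\mathcal{L}) + \sigma u$, where $\sigma$ generates $H^1(S^1)$. Dividing its total Chern class by that of $\mathcal{L}$ gives
\begin{equation}\label{unit}
c_i(u \cdot [\mathcal{L}]) = u \cdot (-c_1(\mathcal{L}))^{i-1}.
\end{equation}

\begin{Lem}\label{Factorial}
Let $j \geq 3$ and $\dim(X) \leq j+1$. For every $x \in H^{2j-1,j}(X)$ there is $\beta \in K_1(R)$ with $c_i(\beta) = 0$ for $i<j$ and $c_j(\beta) = (j-1)!\,x$. If $j$ is even, there is also $\beta' \in K_1Sp(R)$ with $c_i(\beta') = 0$ for $i<j$ and $c_j(\beta') = 2(j-1)!\,x$.
\end{Lem}

\begin{proof}
For $r \geq 1$, the spectrum $f_r\mathcal{K}$ is $r$-connective by Lemma \ref{Connectivity}, because $\Omega^r_{\Gm}\mathcal{K} = \Sigma^r\mathcal{K}$. Let $p_r$ be the projection $f_r\mathcal{K} \rightarrow \Z(r)[2r]$. The space $\Omega^\infty f_r\mathcal{K}$ is $r$-effective, so $c_i$ vanishes on it for $i<r$. By Lemma \ref{Loops} and Proposition \ref{Slice}, its reduced cohomology in bidegree $(2r,r)$ is $\Z \cdot p_r$, and this group is detected on the Bott class $T^r \rightarrow \Omega^\infty f_r\mathcal{K}$. The $r$-th Chern class of the Bott class is $\pm(r-1)!$. Hence $c_r = \pm(r-1)!\,p_r$ on $\Omega^\infty f_r\mathcal{K}$.

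For the first statement, it thus suffices to lift $x$ to $\pi_1(f_j\mathcal{K}(X))$. The obstruction is an element $y \in \pi_0(f_{j+1}\mathcal{K}(X))$ which maps to zero in $K_0(R)$. So $j!\,p_{j+1}(y) = 0$ in $CH^{j+1}(X)$, and $p_{j+1}(y) = 0$ by Lemma \ref{Artin}. Therefore $y$ comes from $\pi_0(f_{j+2}\mathcal{K}(X))$. This group is zero, as $j+2 > \dim(X)$.

For the second statement, let $\beta'$ be the hyperbolic image of $\beta$. Its image in $K_1(R)$ is the sum of $\beta$ and its dual, so $c_i(\beta') = (1+(-1)^i)c_i(\beta)$.
\end{proof}

\subsection{Classification of stably isomorphic modules}\label{3.3}

For a projective module $P$ of rank $n$, we put
\[
C(P) = \coker\big(\Delta_P^{n+1}: K_1(R) \rightarrow H^{2n+1,n+1}(X)\big).
\]
For a symplectic module $P$ of rank $n$, we put
\[
C_{Sp}(P) = \coker\big(\Delta_P^{n+2}: K_1Sp(R) \rightarrow H^{2n+3,n+2}(X)\big).
\]

\begin{Thm}\label{Classification}
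Let $R$ be a smooth affine algebra over an algebraically closed field and let $n \geq 2$.
\begin{itemize}
\item[a)] Assume that $\dim(R) \leq n+2$. A class $\xi \in K_0(R)$ of rank $n$ is the class of a projective module $P$ if and only if $c_{n+1}(\xi) = c_{n+2}(\xi) = 0$. In this case, the isomorphism classes of projective modules with class $\xi$ are in bijection with $C(P)$. This group is killed by $n!$.
\item[b)] Assume that $n$ is even and $\dim(R) \leq n+3$. A class $\xi \in K_0Sp(R)$ of rank $n$ is the class of a symplectic module $P$ if and only if $c_{n+2}(\xi) = 0$. In this case, the isometry classes of symplectic modules with class $\xi$ are in bijection with $C_{Sp}(P)$. This group is killed by $2(n+1)!$.
\end{itemize}
\end{Thm}

\begin{proof}
We prove both statements together. In a), put $G_j = GL_j$, $\epsilon = 1$ and $\Gamma = K_1(R)$. In b), put $G_j = Sp_j$ and $\epsilon = 2$, let $\Gamma$ be the image of $K_1Sp(R)$ in $K_1(R)$, and let the indices $i,j$ run through even integers only. In both cases $m = n+\epsilon$ satisfies $m \geq 3$ and $\dim(X) \leq m+1$.

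The map $BG_{j-\epsilon} \rightarrow BG_j$ is a base change of $BGL_{j-1} \rightarrow BGL_j$. In the symplectic case, this holds because the last column identifies both $Sp_j/Sp_{j-2}$ and $GL_j/GL_{j-1}$ with $\A^j \setminus 0$ up to motivic equivalence. So for $j \geq m$, Theorem \ref{Lifting} shows that
\[
\Map(X,BG_{j-\epsilon}) \rightarrow \mathrm{fib}\big(\Map(X,BG_j) \xrightarrow{c_j} \Map(X,K(\Z(j),2j))\big)
\]
is bijective on $\pi_0$ and surjective on $\pi_1$ at every base point. In particular, a $G_j$-bundle reduces to $G_{j-\epsilon}$ if and only if $c_j$ vanishes on it. Descending from a representative of $\xi$ of large rank gives the existence statements.

Now let $P_j$ be the stabilization of $P$ to rank $j$, and let $\Gamma_j$ be the image of $\pi_1(\Map(X,BG_j),P_j)$ in $K_1(R)$. The union of the $\Gamma_j$ is $\Gamma$. Indeed, this holds for a trivial bundle, the union can only grow when a summand is added, and $P$ is a summand of a trivial bundle. For $j \geq m$, the long exact homotopy sequence shows that
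\begin{itemize}
\item the fiber of $\pi_0\Map(X,BG_{j-\epsilon}) \rightarrow \pi_0\Map(X,BG_j)$ over $P_j$ is in bijection with $H^{2j-1,j}(X)/\Delta^j_P(\Gamma_j)$;
\item $\Gamma_{j-\epsilon} = \Gamma_j \cap \ker(\Delta^j_P)$.
\end{itemize}
As $H^{2i-1,i}(X) = 0$ for $i > \dim(X)+1$, the group $\Gamma_j$ consists of those $\beta \in \Gamma$ for which $\Delta^i_P(\beta) = 0$ for all $i>j$.

Let $i>m$. Then $H^{2i-1,i}(X)$ is divisible by Lemma \ref{Artin}. By Lemma \ref{Factorial}, we can therefore alter any $\beta \in \Gamma$ so that $\Delta^i_P(\beta)$ takes a prescribed value, without changing $\Delta^j_P(\beta)$ for $j<i$. Doing so for increasing $i$, we find that $\Delta^j_P(\Gamma_j) = H^{2j-1,j}(X)$ for $j>m$ and that $\Delta^m_P(\Gamma_m) = \Delta^m_P(\Gamma)$.

Hence every bundle in the stable class of $P$ becomes isomorphic to $P_m$ after one stabilization, and these bundles are classified by $H^{2m-1,m}(X)/\Delta^m_P(\Gamma)$. The bounds on the exponent follow from Lemma \ref{Factorial} with $j = m$.
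\end{proof}

Part a) contains Theorem B. We now apply part b) in rank $2$. An orientation of a projective module of rank $2$, i.e. a trivialization of its determinant, is the same as a symplectic form on it. For every commutative ring, the Karoubi periodicity sequence identifies $\VSL(R) \cong W_{SL}(R)$ with the kernel of $K_0Sp(R) \rightarrow K_0(R)$ (cp. \cite[Section 2.1]{Sy2}).

\begin{Thm}\label{Oriented}
Let $R$ be a smooth affine algebra of dimension $\leq 5$ over an algebraically closed field and let $P$ be an oriented projective $R$-module of rank $2$. Let $\mathcal{S}(P)$ be the set of isomorphism classes of oriented projective modules whose underlying module is stably isomorphic to $P$. Then the map
\[
\mathcal{S}(P) \rightarrow \VSL(R), \qquad Q \mapsto [Q]-[P],
\]
is surjective. Each of its fibers is in bijection with the group
\[
C_{Sp}(P) = H^{7,4}(X)/\{c_4(\beta)+c_2(P)c_2(\beta) \mid \beta \in K_1Sp(R)\}.
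\]
This group is killed by $12$, and it is zero if $\dim(R) \leq 4$.
\end{Thm}

\begin{proof}
Every class in $[P]+\VSL(R) \subset K_0Sp(R)$ has total Chern class $1+c_2(P)$. So Theorem \ref{Classification} b) gives all the statements except the last. If $\dim(R) \leq 4$, then $H^{7,4}(X)$ is divisible by Lemma \ref{Artin}, and so $C_{Sp}(P) = 0$.
\end{proof}

\begin{Thm}\label{Main}
Let $R$ be a smooth affine algebra of dimension $\leq 5$ over an algebraically closed field. All stably free $R$-modules of rank $2$ are free if and only if $\VSL(R) = 0$ and $c_4: K_1Sp(R) \rightarrow H^{7,4}(X)$ is surjective. The second condition holds if $\dim(R) \leq 4$.
\end{Thm}

\begin{proof}
Every stably free module is orientable, and all orientations of $R^2$ are isomorphic. So all stably free modules of rank $2$ are free if and only if $\mathcal{S}(R^2)$ has exactly one element. Now apply Theorem \ref{Oriented} with $P = R^2$.
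\end{proof}

\subsection{Examples}\label{3.4}

Both examples have the form $X = X' \times \Gm$. If $u$ is the coordinate on $\Gm$, then
\begin{equation}\label{split}
\begin{aligned}
K_1(X) &= K_1(X') \oplus u \cdot K_0(X'),\\
H^{2j+1,j+1}(X) &= H^{2j+1,j+1}(X') \oplus u \cdot CH^j(X').
\end{aligned}
\end{equation}
The first example follows Mohan Kumar \cite{MK} in removing a hypersurface over $k(t)$ all of whose closed points have degree divisible by a given prime. We use norm forms, because they make $\VSL$ easy to compute.

\begin{Prop}\label{Ex5}
Let $k$ be any algebraically closed field. Let $X' \subset \Gm \times \PP^2 \times \PP^1$, with coordinates $t$, $[x_0:x_1:x_2]$ and $[y_0:y_1]$, be the open subset defined by
\[
(x_0^3+tx_1^3+t^2x_2^3-3tx_0x_1x_2)(y_0^3+ty_1^3) \neq 0.
\]
Let $R$ be the coordinate ring of the smooth affine fivefold $X = X' \times \Gm$. Then $\VSL(R) = 0$, but there is a stably free $R$-module of rank $2$ which is not free.
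\end{Prop}

\begin{proof}
Let $R' = R[\tau]/(\tau^3-t)$. The two cubic forms are the norms of $x_0+\tau x_1+\tau^2x_2$ and $y_0+\tau y_1$. So $Spec(R')$ is isomorphic to $\Gm^4 \times (\A^1 \setminus \{0,1\})$ if $char(k) \neq 3$, and to $\Gm^2 \times \A^3$ otherwise. Projective modules over polynomial and Laurent polynomial extensions of a principal ideal domain are free \cite{Sw}. Splitting off hyperbolic planes, we see that all symplectic $R'$-modules are hyperbolic. Thus $\VSL(R') = 0$.

Let $s: R' \rightarrow R$ be the coefficient of $1$ in the basis $1,\tau,\tau^2$. The bilinear form $s(ab)$ is the orthogonal sum of $\langle 1 \rangle$ and a hyperbolic plane. So for every symplectic $R$-module $Q$, the Scharlau transfer of $Q \otimes R'$ along $s$ is $Q \perp H(Q)$, where $H$ is the hyperbolic functor. Restriction followed by transfer is therefore the identity on $\ker(K_0Sp(R) \rightarrow K_0(R))$. Hence $\VSL(R) = 0$.

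Let $U \subset \PP^2_F \times \PP^1_F$ be the generic fiber of $X' \rightarrow \Gm$, where $F = k(t)$. The two norm forms remain anisotropic over extensions of $F$ of degree prime to $3$. So all closed points outside $U$ have degree divisible by $3$, and the degree defines a surjection $CH^3(U) \rightarrow \Z/3$. By (\ref{split}), we obtain a surjection
\[
\delta: H^{7,4}(X) \rightarrow CH^3(X') \rightarrow CH^3(U) \rightarrow \Z/3,
\]
which factors through $H^{7,4}(U \times \Gm)$.

The group $K_1(U \times \Gm)$ is generated by $K_1(U)$ and the classes $u \cdot [\mathcal{O}(a,b)]$. The map $\delta \circ c_4$ vanishes on $K_1(U)$ by construction. By (\ref{unit}), it sends $u \cdot [\mathcal{O}(a,b)]$ to $-3a^2b = 0$. So $c_4$ is not surjective, even on $K_1(R)$, and the statement follows from Theorem \ref{Main}.
\end{proof}

The second example uses Koll\'ar's method \cite{Ko} of controlling the degrees of curves on a hypersurface by a generic projection.

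\begin{Prop}\label{ExP}
Let $char(k) = 0$ and $n \geq 2$. There are a smooth affine $k$-algebra $R$ of dimension $n+2$ and an invertible $R$-module $\mathcal{L}$ such that
\[
C(R^n) = 0 \qquad \text{and} \qquad C(R \oplus \mathcal{L} \oplus \dots \oplus \mathcal{L}^{\otimes(n-1)}) \cong \Z/n!.
\]
\end{Prop}

\begin{proof}
Let $e = n!\,(n+1)!$ and let $g: \PP^n \rightarrow \PP^{n+1}$ be the finite morphism given by $n+2$ general forms of degree $e$. Forms of degree $e$ separate any $n+2$ points. So the requirement that $n+2$ given distinct points have the same image imposes $(n+1)^2$ conditions on $g$. As $(n+1)^2 > n(n+2)$, every fiber of $g$ has at most $n+1$ points.

Let $D = g(\PP^n)$. Every integral curve $C \subset D$ is the image of an integral curve $C' \subset \PP^n$ under a map of degree $r \leq n+1$, and $r\deg(C) = e\deg(C')$. Hence $n!$ divides $\deg(C)$. For the smooth affine variety $X' = \PP^{n+1} \setminus D$, the group $CH^n(X')/n!$ is therefore cyclic of order $n!$. It is generated by $h^n$, where $h$ is the hyperplane class.

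Let $Spec(R) = X' \times \Gm$ and $\mathcal{L} = \mathcal{O}(1)$. Let $Q$ be a bundle of rank $n$ pulled back from $X'$. The group $C(Q)$ is killed by $n!$, and $H^{2n+1,n+1}(X')$ is divisible by Lemma \ref{Artin}. Moreover, $K_0(X')$ is generated by the classes of the bundles $\mathcal{O}(a)$. So (\ref{unit}) and (\ref{split}) identify $C(Q)$ with the quotient of $CH^n(X')/n!$ by the elements
\[
\sum_{i=0}^{n}(-ah)^ic_{n-i}(Q) = c_n(Q \otimes \mathcal{O}(-a)), \qquad a \in \Z.
\]
If $Q$ is trivial, then $a=1$ gives a generator. If $Q = \mathcal{O} \oplus \dots \oplus \mathcal{O}(n-1)$, then these elements are $\prod_{i=0}^{n-1}(i-a)\,h^n$, and they are all divisible by $n!$.
\end{proof}

So the bound $n!$ in Theorem \ref{Classification} a) is attained. For $n=2$, Theorems \ref{Classification} and \ref{Main} give the following consequence.

\begin{Kor}
Over every algebraically closed field of characteristic $0$, there is a smooth affine algebra $R$ of dimension $4$ with $\VSL(R) = 0$ which has a non-cancellative projective module of rank $2$.
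\end{Kor}

\begin{thebibliography}{AHW}

\bibitem[ABH]{ABH} A. Asok, T. Bachmann, M. J. Hopkins, \emph{On $\mathbb{P}^1$-stabilization in unstable motivic homotopy theory}, arXiv:2306.04631.

\bibitem[AF]{AF} A. Asok, J. Fasel, \emph{Splitting vector bundles outside the stable range and $\mathbb{A}^1$-homotopy sheaves of punctured affine spaces}, J. Amer. Math. Soc. 28 (2015).

\bibitem[AFH]{AFH} A. Asok, J. Fasel, M. J. Hopkins, \emph{Localization and nilpotent spaces in $\mathbb{A}^1$-homotopy theory}, Compos. Math. 158 (2022); arXiv:1909.05185.

\bibitem[AHW]{AHW} A. Asok, M. Hoyois, M. Wendt, \emph{Affine representability results in $\mathbb{A}^1$-homotopy theory I, II}, Duke Math. J. 166 (2017) and Geom. Topol. 22 (2018).

\bibitem[BH]{BH} T. Bachmann, M. J. Hopkins, \emph{Motivic Eilenberg--Mac Lane spaces at the characteristic}, arXiv:2611.02320.

\bibitem[BOS]{BOS} T. Brazelton, M. Opie, T. Syed, \emph{On algebraic vector bundles of rank $2$ over smooth affine fourfolds}, arXiv:2507.21029.

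\bibitem[C]{C} R. Carlier, \emph{Milnor-Witt $K$-theory and Witt $K$-theory of a field}, arXiv:2306.16985.

\bibitem[CHK]{CHK} J.-L. Colliot-Th\'el\`ene, R. Hoobler, B. Kahn, \emph{The Bloch--Ogus--Gabber theorem}, Fields Inst. Commun. 16 (1997).

\bibitem[D]{D} P. Du, \emph{Enumerating non-stable vector bundles}, arXiv:1911.01776.

\bibitem[DP]{DP} A. Druzhinin, I. Panin, \emph{Surjectivity of the \'etale excision map for homotopy invariant framed presheaves}, Proc. Steklov Inst. Math. 320 (2023).

\bibitem[F]{F} J. Fasel, \emph{Suslin's cancellation conjecture in the smooth case}, arXiv:2111.13088.

\bibitem[FRS]{FRS} J. Fasel, R. A. Rao, R. G. Swan, \emph{On stably free modules over affine algebras}, Publ. Math. IH\'ES 116 (2012).

\bibitem[GL]{GL} T. Geisser, M. Levine, \emph{The $K$-theory of fields in characteristic $p$}, Invent. Math. 139 (2000).

\bibitem[GP]{GP} G. Garkusha, I. Panin, \emph{Framed motives of algebraic varieties (after V. Voevodsky)}, J. Amer. Math. Soc. 34 (2021).

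\bibitem[JT]{JT} I. James, E. Thomas, \emph{An approach to the enumeration problem for non-stable vector bundles}, J. Math. Mech. 14 (1965).

\bibitem[Ka]{Ka} K. Kato, \emph{Symmetric bilinear forms, quadratic forms and Milnor $K$-theory in characteristic two}, Invent. Math. 66 (1982).

\bibitem[Ko]{Ko} J. Koll\'ar et al., \emph{Trento examples}, in: Classification of irregular varieties, Lecture Notes in Math. 1515, Springer, 1992.

\bibitem[L]{L} M. Levine, \emph{The homotopy coniveau tower}, J. Topol. 1 (2008).

\bibitem[Ma]{Ma} D. Maity, \emph{Connectivity of the slice filtration}, arXiv:2609.34535.

\bibitem[MK]{MK} N. Mohan Kumar, \emph{Stably free modules}, Amer. J. Math. 107 (1985).

\bibitem[Mo]{Mo} F. Morel, \emph{$\mathbb{A}^1$-algebraic topology over a field}, Lecture Notes in Math. 2052, Springer, 2012.

\bibitem[OVV]{OVV} D. Orlov, A. Vishik, V. Voevodsky, \emph{An exact sequence for $K^M_*/2$ with applications to quadratic forms}, Ann. of Math. 165 (2007).

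\bibitem[S1]{S1} A. A. Suslin, \emph{A cancellation theorem for projective modules over algebras}, Dokl. Akad. Nauk SSSR 236 (1977).

\bibitem[S2]{S2} A. A. Suslin, \emph{On the $K$-theory of algebraically closed fields}, Invent. Math. 73 (1983).

\bibitem[Sw]{Sw} R. G. Swan, \emph{Projective modules over Laurent polynomial rings}, Trans. Amer. Math. Soc. 237 (1978).

\bibitem[Sy1]{Sy1} T. Syed, \emph{The cancellation of projective modules of rank $2$ with a trivial determinant}, arXiv:1902.01130.

\bibitem[Sy2]{Sy2} T. Syed, \emph{Symplectic orbits of unimodular rows}, arXiv:2010.06669.

\bibitem[V1]{V1} V. Voevodsky, \emph{On the zero slice of the sphere spectrum}, Proc. Steklov Inst. Math. 246 (2004).

\bibitem[V2]{V2} V. Voevodsky, \emph{On motivic cohomology with $\mathbb{Z}/l$-coefficients}, Ann. of Math. 174 (2011).

\end{thebibliography}

\end{document}
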